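\documentclass[10pt,a4paper,fleqn]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amsthm,amssymb,booktabs,enumitem}
\usepackage[authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\din}{\delta^-}
\newcommand{\dout}{\delta^+}

\title{Capacity Modification for Degree-Bounded Arborescences:\\
One Additional Unit Suffices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study spanning arborescences of a digraph in which each vertex has a
capacity that limits its number of children. We give a deterministic
polynomial-time algorithm that either proves the capacities infeasible or finds
an arborescence exceeding each of them by at most one. The minimum degree
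arborescence problem can therefore be approximated to within one of the
optimum. This improves the additive error of two obtained by Bansal, Khandekar
and Nagarajan, and it is best possible unless $\mathrm P=\mathrm{NP}$. In a
$k$-arc-strong digraph, the same algorithm finds an arborescence in which a
vertex of out-degree $d$ has at most $\lceil(d-1)/k\rceil+1$ children. This
bound is tight for all $d\geq k\geq2$. In particular, the bound $d/k+1$
conjectured by Bang-Jensen, Thomass\'e and Yeo fails for every $k\geq3$.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

A message broadcast from one node of a directed network travels along a
spanning arborescence, and each node can usually forward it to only a few
others. Deciding whether an arborescence respects such capacities is
NP-complete, since unit capacities ask for a Hamiltonian path. The natural
question is how much the capacities must be raised before a solution can be
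found efficiently.

In undirected graphs, one additional unit at each vertex is enough
\citep{fr1994}. In digraphs, \citet{bkn2009} show that two units are enough. To
our knowledge, this guarantee has not been improved since it was presented in
2008, and it has remained open whether one unit suffices in digraphs as well.

Our first result shows that it does. Whenever the standard linear programming
relaxation is feasible, we find in polynomial time an arborescence that exceeds
every capacity by at most one. If $\Delta^*$ denotes the smallest possible
maximum out-degree of an arborescence, we thus obtain maximum out-degree at
most $\Delta^*+1$. This determines both the additive approximability of the
problem and the additive integrality gap of the relaxation.

Our second result settles a conjecture of \citet{bty2003}. They proposed that
every $k$-arc-strong digraph has an arborescence in which a vertex of
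out-degree $d$ has at most $d/k+1$ children. The correct bound turns out to be
$\lceil(d-1)/k\rceil+1$. It agrees with the conjectured bound when $d$ is
congruent to $0$ or $1$ modulo $k$, and it allows one more child otherwise.
Table~\ref{tab:summary} compares both results with the earlier guarantees.

The proof has a parallel in matching markets with couples. \citet{wxb2026}
reduce the increase in total capacity in the theorem of \citet{nv2018} from four
to one. They hold active capacity rows as equalities and replace a group of
rows by a single stronger row that the current point already satisfies. Such a
replacement can shrink the feasible region, which is harmless because the
current point survives. We follow them in holding tight capacity rows as equalities, and our treatment of connectivity resembles their replacement. Once a full
unit of acyclic flow enters a vertex, we replace the cut rows of all sets
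containing that vertex by one row that fixes its inflow. The flow passing
through the vertex at that moment is at most one, and this is the only increase
in capacity that the vertex ever needs. No capacity row is deleted. The main
new step is to show that some further vertex can always be given a full unit of
flow.

\begin{table}[h]
\centering
\caption{Guaranteed number of children of a vertex}
\label{tab:summary}
\small
\begin{tabular}{@{}llll@{}}
\toprule
Setting & \citet{bkn2009} & This paper & Tightness\\
\midrule
Capacity $b_v$, relaxation feasible & $b_v+2$ & $b_v+1$ & Proposition~\ref{prop:tight}\\
Minimum degree arborescence & $\Delta^*+2$ & $\Delta^*+1$ & Unless $\mathrm P=\mathrm{NP}$\\
$k$-arc-strong, out-degree $d$ & $\lceil d/k\rceil+2$ & $\lceil(d-1)/k\rceil+1$ & Proposition~\ref{prop:tight}\\
\bottomrule
\end{tabular}
\end{table}

After discussing earlier work in Section~\ref{sec:related} and fixing notation
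in Section~\ref{sec:model}, we state the results in Section~\ref{sec:results}
and describe the algorithm in Section~\ref{sec:lp}. The two longer proofs are
in Appendix~\ref{app:proofs}.

\section{Related work}
\label{sec:related}

For undirected graphs, \citet{fr1994} obtain additive error one by local
search. \citet{goemans2006} and \citet{sl2015} obtain errors two and one,
respectively, without exceeding the optimal cost. Recent work reduces the
running time in the unweighted case \citep{bfw2026}.

Local search has given weaker guarantees in digraphs. The algorithms of
\citet{kr2001} and \citet{kkrr2004} take quasi-polynomial time and lose a
multiplicative factor as well as an additive logarithmic term. \citet{dz2017}
achieve $(1+\varepsilon)\Delta^*+O(\log n/\log\log n)$ in polynomial time.
Iterative rounding gives $2b_v+2$ \citep{lnss2009} and, as noted above, $b_v+2$
\citep{bkn2009}. Acyclic digraphs can be handled exactly \citep{bty2003}, and
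our algorithm ends by reducing to this case. \citet{bty2003} also prove their
conjecture for $k=2$.

Besides the points shared with \citet{wxb2026}, three ingredients of our
proof have precedents. The local search algorithms already use the fact that
rerouting along a directed path adds at most one child to each vertex.
\citet{zenklusen2012} also modifies constraints during rounding instead of
simply dropping them. The alternating walk in Lemma~\ref{lem:direction}
resembles the one that \citet{dgg1999} use for unsplittable flows. The proof
itself relies only on polynomial-time linear programming and the integrality of
bipartite transportation polytopes.

\section{Arborescences with capacities}
\label{sec:model}

Let $D=(V,A)$ be a loopless digraph with $n$ vertices, $m$ arcs and a root
$r\in V$. Parallel arcs are allowed. For $S\subseteq V$, let $\din(S)$ and
$\dout(S)$ be the sets of arcs entering and leaving $S$, and put
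$d_D^+(v)=|\dout(v)|$. For $x\in\mathbb R^A$ and $B\subseteq A$, write
$x(B)=\sum_{a\in B}x_a$. For $v\notin S$, write $x(S,v)$ for the total value of
$x$ on the arcs from $S$ to $v$.

An \emph{arborescence} rooted at $r$ is a set $T\subseteq A$ that contains no
directed cycle, no arc entering $r$, and exactly one arc entering every other
vertex. Arborescences are thus always spanning. The number of children of $v$
in $T$ is $d_T^+(v)$. The digraph is \emph{$k$-arc-strong} if at least $k$ arcs
enter every nonempty proper subset of $V$.

Given nonnegative integer capacities $(b_v)_{v\in V}$, the standard relaxation
asks for $x\geq0$ such that
\begin{align}
 x(\din(S))&\geq1 &&\forall\,\varnothing\neq S\subseteq V\setminus\{r\},\label{eq:cut}\\
 x(\dout(v))&\leq b_v &&\forall v\in V.\label{eq:cap}
\end{align}
The incidence vector of any arborescence within the capacities is a solution.
The system can be solved in polynomial time, because \eqref{eq:cut} can be
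separated by minimum cut computations.

\section{Existence results}
\label{sec:results}

We first record the guarantee that we improve.

\begin{theorem}[\citealp{bkn2009}]
If \eqref{eq:cut}--\eqref{eq:cap} is feasible, then an arborescence $T$ rooted
at $r$ with $d_T^+(v)\leq b_v+2$ for all $v\in V$ can be found in polynomial
time.
\end{theorem}

\subsection{A tight additive guarantee}

Both of our upper bounds come from one rounding theorem. Its parameter $\mu$ is
needed only in Section~\ref{subsec:strong} and may be taken to be zero on a
first reading.

\begin{theorem}
\label{thm:main}
Let $x\in\mathbb Q^A_{\geq0}$ satisfy \eqref{eq:cut}, and let $\mu\in[0,1)$ be
a rational number such that $x_a\geq\mu$ whenever $x_a>0$. There is an
arborescence $T$ rooted at $r$ and contained in the support of $x$ such that
\begin{equation*}
 d_T^+(r)\leq\bigl\lceil x(\dout(r))\bigr\rceil,
 \qquad
 d_T^+(v)\leq\bigl\lceil x(\dout(v))+1-\mu\bigr\rceil\quad\forall v\neq r.
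\end{equation*}
It can be found in deterministic polynomial time.
\end{theorem}

Appendix~\ref{app:main} proves the theorem by analyzing the algorithm of
Section~\ref{sec:lp}.

\begin{corollary}
\label{cor:plusone}
Given integer capacities $b$, one can in polynomial time either certify that no
arborescence rooted at $r$ respects them, or find one with $d_T^+(r)\leq b_r$
and $d_T^+(v)\leq b_v+1$ for all $v\neq r$. In particular, an arborescence of
maximum out-degree at most $\Delta^*+1$ can be found in polynomial time.
\end{corollary}

\begin{proof}
If \eqref{eq:cut}--\eqref{eq:cap} is infeasible, no arborescence respects $b$.
Otherwise, apply Theorem~\ref{thm:main} to a solution, with $\mu=0$. For the
last statement, use the smallest common integer capacity for which the
relaxation is feasible. This capacity is at most $\Delta^*$.
\end{proof}

Since $\Delta^*=1$ exactly when a Hamiltonian path starts at $r$, the additive
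error cannot be removed unless $\mathrm P=\mathrm{NP}$.

\subsection{Highly connected digraphs}
\label{subsec:strong}

In a $k$-arc-strong digraph, the constant vector $x\equiv1/k$ satisfies
\eqref{eq:cut}. Theorem~\ref{thm:main} with $\mu=1/k$ gives the next result.

\begin{corollary}
\label{cor:strong}
Let $k\geq2$, let $D$ be $k$-arc-strong, and let $r\in V$. One can find in
polynomial time an arborescence $T$ rooted at $r$ such that
\begin{equation}
 d_T^+(v)\leq\left\lceil\frac{d_D^+(v)-1}{k}\right\rceil+1\qquad\forall v\in V.
 \label{eq:strong}
\end{equation}
\end{corollary}

For example, every $k$-regular $k$-arc-strong digraph has an arborescence in
which no vertex has more than two children. The bound \eqref{eq:strong} cannot
be lowered at any single value of the out-degree.

\begin{proposition}
\label{prop:tight}
For all integers $d\geq k\geq2$, there is a $k$-arc-strong digraph without
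parallel arcs in which every arborescence satisfying \eqref{eq:strong},
whatever its root, attains equality at some vertex of out-degree $d$.
\end{proposition}

Appendix~\ref{app:tight} gives the construction, which has two consequences.

First, the conjecture of \citet{bty2003} is false for every $k\geq3$. An
arborescence with $d_T^+(v)\leq d_D^+(v)/k+1$ for all $v$ satisfies
\eqref{eq:strong}. In the digraph for $d=k+2$, it must therefore give three
children to a vertex of out-degree $k+2$. This exceeds $(k+2)/k+1$.

Second, the relaxation has additive integrality gap exactly one. In the digraph
for $d=k=2$, the vector $x\equiv1/2$ is feasible for the capacities
$b_v=\lceil d_D^+(v)/2\rceil$. An arborescence within these capacities would
satisfy \eqref{eq:strong}, so it would give two children to a vertex of
capacity one.

\section{Linear programming formulation}
\label{sec:lp}

Fix $x$ and $\mu$ as in Theorem~\ref{thm:main}, and let $c_v$ be the integer
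bound on $d_T^+(v)$ stated there. Delete all arcs entering $r$ and all arcs
with $x_a=0$. Then \eqref{eq:cut} still holds, and $x_a\geq\mu$ for every arc.
The vector $x$ does not change during the algorithm.

\subsection{States}

A \emph{state} consists of four objects:
\begin{itemize}[nosep]
 \item a set $R\ni r$ of \emph{settled} vertices, with complement $N=V\setminus R$;
 \item a set $Q\subseteq V\setminus\{r\}$;
 \item a \emph{flow} $f\in\mathbb Q^A_{\geq0}$;
 \item a \emph{reserve} $g\in\mathbb Q^A_{\geq0}$, which is zero except on arcs from $R$ to $N$.
\end{itemize}
An arc with $f_a>0$ is a \emph{flow arc}. Put $\ell_v=1$ if $v\in Q$ and
$\ell_v=1-\mu$ otherwise. Define the slack at $w\in R$ and the flow absorbed at
$v\in N$ by
\begin{equation*}
 s_w=c_w-f(\dout(w))-g(\dout(w)),\qquad h_v=f(\din(v))-f(\dout(v)).
\end{equation*}
A state is required to satisfy the linear constraints
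\begin{align}
 s_w&\geq0 &&\forall w\in R,\tag{C1}\label{C1}\\
 f(\din(w))&=\ell_w &&\forall w\in R\setminus\{r\},\tag{C2}\label{C2}\\
 h_v&\geq\ell_v-(1-\mu) &&\forall v\in N,\tag{C3}\label{C3}\\
 h_v+g(\din(v))&\geq x(R,v) &&\forall v\in N,\tag{C4}\label{C4}\\
 f(\din(v))&\leq\ell_v &&\forall v\in N,\tag{C5}\label{C5}
\end{align}
and two conditions on the support of $f$:
\begin{align}
 &\text{the flow arcs contain no directed cycle,}\tag{C6}\label{C6}\\
 &\text{every flow arc with tail in $R$ has its head in $Q$.}\tag{C7}\label{C7}
\end{align}

Constraint \eqref{C2} is the single row that replaces the cut rows of the sets
containing $w$. Constraint \eqref{C4} says that the weight that $x$ sends from
$R$ to $v$ is still delivered, either by the flow along any route or by the
reserve. The set $Q$ affects the linear constraints only when $\mu>0$. A vertex
outside $Q$ receives its last $\mu$ units of inflow later, directly from a
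settled vertex.

Call $v\in N$ \emph{full} if \eqref{C5} is tight. Constraint \eqref{C3} reads
$h_v\geq\mu$ for $v\in Q$ and $h_v\geq0$ otherwise. Together with \eqref{C5},
it gives
\begin{equation}
 f(\dout(v))\leq1-\mu\quad\forall v\in N,
 \qquad\text{with strict inequality if $v$ is not full.}
 \label{eq:outflow}
\end{equation}

Let $U$ be the set of vertices of $N$ from which a directed path of flow arcs
leads to $R$, and let $F=N\setminus U$. An arc is \emph{free} if its tail is in
$N$ and its head is in $F$. The \emph{active variables} are the positive $f_a$
on arcs that are not free, the positive $g_a$, and the positive $s_w$.

With $R$ and $Q$ fixed, let $P$ be the polytope of nonnegative pairs $(f,g)$
that satisfy \eqref{C1}--\eqref{C5} and in which every $f_a$, $g_a$ and $s_w$
is zero, apart from the active variables and the flows on free arcs. In
particular, every tight capacity row is an equality of $P$. The current pair
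$(f,g)$ belongs to $P$.

\subsection{The algorithm}

Start with $R=\{r\}$, $Q=\varnothing$, $f=0$, and $g_a=x_a$ for
$a\in\dout(r)$. This is a state. While $N\neq\varnothing$, carry out the first
applicable step below.

\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=4.2em]
 \item Suppose that some $v\in N$ is full. Move $v$ to $R$ and set $g=0$ on
 $\din(v)$. Set $g_a=x_a$ on every arc $a$ from $v$ to $N$. Then consider each
 $y\notin Q$ that is the head of a flow arc leaving $v$. Choose one such arc
 $a$, increase $f_a$ by $\mu$, and add $y$ to $Q$. If $y\in N$, also decrease
 $g_a$ by $\mu$.

 \item Suppose that $g(\din(y))>0$ for some $y\in F$. Add $y$ to $Q$. On the
 arcs $a$ entering $y$, transfer value from $g_a$ to $f_a$ until either
 $g(\din(y))=0$ or $f(\din(y))=1$.

 \item For each active variable, find a vertex of $P$ that minimizes it, and
 cancel flow around directed cycles until none remains. Replace $(f,g)$ by one
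 of the resulting points at which some vertex of $N$ is full or some active
 variable has become zero.
\end{enumerate}

When $N=\varnothing$, select one flow arc entering each $v\neq r$ so that at
most $c_w$ selected arcs leave each $w\in V$. Return the selected arcs.

\section{Conclusion}

One additional unit of capacity at each vertex is enough to find a spanning
arborescence in polynomial time, so the directed problem has the same optimal
guarantee as the undirected one. The same rounding gives the exact bound on the
number of children in $k$-arc-strong digraphs.

The algorithm solves $O(nm^2)$ linear programs, and we have not tried to
optimize this number. A fast combinatorial algorithm with additive error one
would be of interest. Our results do not involve arc costs. In that setting,
\citet{bkn2009} show that the cost of the relaxation cannot be preserved with
a constant additive increase in the capacities.

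\appendix
\section{Proofs}
\label{app:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{app:main}

We show that each step can be carried out and produces a state. We then bound
the number of steps and construct the arborescence.

\paragraph{Step 1.}
Before the step, $f(\dout(v))\leq1-\mu$ by \eqref{eq:outflow}. Because
$x_a\geq\mu$, the reserve remains nonnegative and $f_a+g_a$ increases by at
most $x_a$ on each arc $a$ leaving $v$. After the step, therefore,
\begin{equation*}
 f(\dout(v))+g(\dout(v))\leq1-\mu+x(\dout(v))\leq c_v .
\end{equation*}
The slack of the other settled vertices does not decrease, so \eqref{C1} holds.
Constraint \eqref{C2} holds at $v$ because $v$ was full.

At a vertex $y$ added to $Q$, the inflow and $\ell_y$ both increase by $\mu$
and the outflow is unchanged. This preserves \eqref{C2} if $y\in R$, and it
preserves \eqref{C3} and \eqref{C5} if $y\in N$. At every remaining $y\in N$,
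both sides of \eqref{C4} increase by $x(\{v\},y)$. The set of flow arcs is
unchanged, which gives \eqref{C6}. The additions to $Q$ give \eqref{C7}.

\paragraph{Step 2.}
The transfer leaves the slacks and the left side of \eqref{C4} unchanged.
Conditions \eqref{C2}, \eqref{C5} and \eqref{C7} are immediate.

For \eqref{C3}, we need $h_y\geq\mu$. If the transfer ends with $g(\din(y))=0$,
then $h_y\geq x(R,y)\geq\mu$ by \eqref{C4}, since there is an arc from $R$ to
$y$. If it ends with $f(\din(y))=1$, then $h_y\geq\mu$ because the outflow of
$y$ is still at most $1-\mu$.

All new flow arcs lead from $R$ to $y$. Membership in $U$ depends only on the
flow arcs with tail in $N$, so $U$ and $F$ do not change. Hence no path of flow
arcs leads from $y$ to $R$, and \eqref{C6} holds.

\paragraph{An improving direction.}
Consider a state to which Step~3 is applied. No vertex is full, and no positive
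reserve enters $F$. We use three facts.

\begin{enumerate}[label=(F\arabic*),leftmargin=3.1em]
 \item \emph{Every flow arc with an end in $N$ has value in $(0,1)$.}

 This follows from \eqref{C5} and \eqref{eq:outflow}, as no vertex is full.

 \item \emph{Among the flow arcs and free arcs, none leaves $F$, and every
 directed cycle lies in $F$.}

 A flow arc from $F$ to $R\cup U$ would put its tail in $U$, and free arcs end
 in $F$. A cycle that is not contained in $F$ therefore avoids $F$. It then
 consists of flow arcs, contrary to \eqref{C6}.

 \item \emph{If $\varnothing\neq S\subseteq F$ and every arc of $D$ entering
 $S$ has its tail in $R$, then $f(\din(S))\geq1$.}

 No positive reserve enters $S$, so \eqref{C4} and \eqref{eq:cut} give
 \begin{equation*}
  f(\din(S))\geq f(\din(S))-f(\dout(S))=\sum_{v\in S}h_v
  \geq\sum_{v\in S}x(R,v)=x(\din(S))\geq1 .
 \end{equation*}
\end{enumerate}

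Let $P^+$ be the polyhedron obtained from $P$ by omitting \eqref{C5}.

\begin{lemma}
\label{lem:direction}
Some active variable is zero at some point of $P^+$.
\end{lemma}

\begin{proof}
We represent the variables as the arcs of a network $H$. It has a source $w^+$
for each $w\in R$, a sink $w^-$ for each $w\in R\setminus\{r\}$, a node $v$ and
a sink $v^*$ for each $v\in N$, and one further sink $\tau$. Its arcs are as
follows.
\begin{itemize}[nosep]
 \item For each flow arc or free arc $a$ from $u$ to $v$, an arc of value $f_a$
 leads from $u$ to $v$. Here we read $u^+$ for $u$ if $u\in R$, and $v^-$ for
 $v$ if $v\in R$.
 \item For each arc $a$ from $w$ to $v$ with $g_a>0$, an arc of value $g_a$
 leads from $w^+$ to $v^*$.
 \item For each $v\in N$, an arc of value $h_v$ leads from $v$ to $v^*$.
 \item For each $w\in R$ with $s_w>0$, an arc of value $s_w$ leads from $w^+$
 to $\tau$.
\end{itemize}
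Call an arc of $H$ active if its variable is active. Value is conserved at each
$v\in N$. The total leaving $w^+$ is $c_w$, the total entering $w^-$ is
$\ell_w$, and the total entering $v^*$ is the left side of \eqref{C4}. All arcs
at $w^+$ and $w^-$ are active.

Some flow arc $e$ leads from $R$ to $N$. If $U=\varnothing$, this is (F3) with
$S=N$. Otherwise, follow flow arcs backward from a vertex of $U$. Every vertex
of $N$ with positive outflow has positive inflow, so by \eqref{C6} we reach
$R$. Let $y_0$ be the head of $e$.

We construct a walk in $H$ that may traverse arcs forward or backward. It
starts at $y_0^*$, goes backward to $y_0$, and goes backward along $e$ to a
source. It then continues by the rules below. They ensure that it arrives at a
node $w^+$ or $w^-$ only along an arc of nonintegral value. For $e$, this holds
by (F1).

\begin{enumerate}[label=(W\arabic*),leftmargin=3.3em]
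 \item \emph{At $w^+$.} Since $c_w$ is an integer, a second arc of nonintegral
 value leaves $w^+$. Follow it forward.

 \item \emph{At $w^-$.} Follow a second arc of nonintegral value backward. If
 $w\in Q$, such an arc exists because the total entering $w^-$ is one. If
 $w\notin Q$, then by \eqref{C7} every flow arc entering $w$ has its tail in
 $N$. By \eqref{eq:outflow}, each has value less than $1-\mu=\ell_w$. Thus there
 are at least two, and their values are nonintegral.

 \item \emph{At $v^*$.} The walk has arrived along a reserve arc, so $v\in U$.
 Go backward to $v$.

 \item \emph{At $u\in U$.} If the last move was forward, go forward along a
 flow arc from $u$ to $R\cup U$. Such an arc exists by the definition of $U$.
 If the last move was backward, go backward along a flow arc entering $u$. Such
 an arc exists because $u$ has positive outflow and $h_u\geq0$. In both cases
 the arc is active, and it is nonintegral by (F1).

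 \item \emph{At $y\in F$, reached forward along an arc $a$.} Rule (W4) never
 moves forward into $F$, so $a$ is a flow arc with tail in $R$. Let $S\ni y$ be
 the set of vertices from which $y$ is reachable in the induced digraph $D[F]$.
 No arc enters $S$ from $F\setminus S$. If an arc of $D$ enters $S$ from $U$,
 let $a'$ be such an arc; it is free. Otherwise, (F3) applies to $S$. As
 $f_a<1$, a flow arc $a'\neq a$ then enters $S$ from $R$, and it is nonintegral
 by (F1). In either case, take a simple path in $D[F]$ from the head of $a'$ to
 $y$, possibly of length zero. Its arcs are free. Go backward along this path
 and then backward along $a'$.
\end{enumerate}

By (F2), the backward moves in (W2) and (W4) do not lead into $F$, so the rules
cover every arrival except at $\tau$. Every arc traversed forward is active,
and no arc is traversed twice in succession. Stop when the walk first reaches
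$\tau$ or repeats a node.

In the first case, let $W$ be the whole walk. It is a simple path from $y_0^*$
to $\tau$, and its last arc is traversed forward. In the second case, let $W$
be the cycle just closed. Its arcs are distinct, and again one of them is
traversed forward. Otherwise $W$ would be a directed cycle of $H$ traversed in
reverse. It would avoid all sources and sinks, and so lie in $F$ by (F2). This
is impossible, because any stretch of the walk inside $F$ is either the single
node $y_0$ or part of one simple path from (W5).

Let $\varepsilon>0$ be the smallest value on a forward arc of $W$. Subtract
$\varepsilon$ on the forward arcs of $W$ and add $\varepsilon$ on its backward
arcs. The net inflow of every node is unchanged, except that in the first case
it rises at $y_0^*$ and falls at $\tau$. All values remain nonnegative, so
\eqref{C1}, \eqref{C2} and \eqref{C4} still hold. No $h_v$ decreases, so
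\eqref{C3} holds as well. The new point lies in $P^+$, and an active variable
is zero there.
\end{proof}

\paragraph{Step 3.}
At any point of $P$, flow is positive only on the current flow arcs and the
free arcs. Free arcs have their tails in $N$, so every point of $P$ satisfies
\eqref{C7}. By (F2), all directed cycles in its flow lie in $F$. Canceling them
lowers some inflows in $F$ and changes no $h_v$ and no active variable. Each
point computed in Step~3 therefore gives a state and still minimizes its
variable over $P$.

By Lemma~\ref{lem:direction}, some active variable $\beta$ is zero at a point
$p^+\in P^+$. Let $p$ be the point computed for $\beta$. Suppose that $\beta$
is positive at $p$ and that no vertex is full at $p$. Then every inequality
\eqref{C5} is strict at $p$, so $(1-\theta)p+\theta p^+\in P$ for small
$\theta>0$. This contradicts the minimality of $\beta$ at $p$. Hence the point
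required in Step~3 exists.

\paragraph{Termination.}
Step~1 is performed at most $n-1$ times. Let $\Phi$ be the number of active
variables, with the positive reserves counted twice. Then $0\leq\Phi\leq3m+n$.
We show that each application of Step~2 or Step~3 creates a full vertex or
decreases $\Phi$.

Step~2 changes neither $F$ nor the slacks. If it does not make $y$ full, it
sets $j\geq1$ positive reserves to zero and creates at most $j$ flow arcs. Thus
$\Phi$ decreases.

After Step~3, no flow arc leaves the old set $F$, by (F2). The set $F$ can
therefore only grow, and every free arc remains free. A variable that is active
after the step was consequently active before it. If no vertex becomes full,
some active variable becomes zero and $\Phi$ decreases.

Since $m\geq n-1$, the algorithm takes $O(nm)$ steps. Each solves at most
$2m+n$ linear programs of polynomial size. Their coefficients come from $x$,
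$c$ and $\mu$, and do not involve the numerical values of the current point.
Their vertices thus have polynomial encoding length. All other updates add or
subtract existing values, entries of $x$, $\mu$ or one, and they keep $f$ and
$g$ between zero and $\max_v c_v$. The running time is therefore polynomial.

\paragraph{The arborescence.}
At termination, $R=V$ and $g=0$. Every $v\neq r$ has inflow $\ell_v>0$, so
$v\in Q$ by \eqref{C7}. Hence
\begin{equation*}
 f(\din(v))=1\quad\forall v\neq r,\qquad f(\dout(w))\leq c_w\quad\forall w\in V.
\end{equation*}
Restricted to nonnegative vectors on the flow arcs, this is a bipartite
transportation problem between tails and heads with integer data. It has an
integral solution, which can be found in polynomial time. Let $T$ be the support
of that solution. Exactly one arc of $T$ enters each $v\neq r$, none enters $r$,
and $T$ has no directed cycle by \eqref{C6}. Thus $T$ is an arborescence rooted
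at $r$ with $d_T^+(w)\leq c_w$ for every $w\in V$. \qed

\subsection{Proof of Proposition~\ref{prop:tight}}
\label{app:tight}

Put $\lambda=\lceil(d-1)/k\rceil$ and $\rho=d-2-(\lambda-1)k$, so that
$\lambda\geq1$ and $0\leq\rho\leq k-1$.

\paragraph{The construction.}
We first allow parallel arcs. Take two vertices $o$ and $z$ with $k$ arcs from
$o$ to $z$, and add $3k$ disjoint gadgets. A gadget consists of vertices
$w_1,\ldots,w_k,t,p$ and, for each $w_i$, a set of $\lambda-1$ pendant
vertices. It has the following arcs.

\begin{center}
\small
\begin{tabular}{@{}lc@{}}
\toprule
Arcs & Multiplicity\\
\midrule
The path $o\to w_1\to\cdots\to w_k\to t$ & $1$\\
$z\to t$, and $t\to w_i$ for each $i$ & $k-1$\\
$w_i\to p$ for each $i$ & $1$\\
From each $w_i$ to each of its pendant vertices & $k$\\
$w_i\to o$ for each $i$ & $\rho$\\
From $t$, $p$ and each pendant vertex to $o$ & $k$\\
\bottomrule
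\end{tabular}
\end{center}

Each $w_i$ has out-degree $2+(\lambda-1)k+\rho=d$. Vertex $z$ has out-degree
$3k(k-1)$, so \eqref{eq:strong} allows it $3k-2$ children.

\paragraph{Connectivity.}
It suffices to show that at least $k$ arcs enter, and at least $k$ arcs leave,
every nonempty set $S$ with $o\notin S$.

If $z\in S$, then $k$ arcs enter $S$ from $o$. Suppose that $z\notin S$ and
that $S$ contains $t$ or some $w_i$ of a gadget. The path of that gadget
supplies one entering arc, and the route $z\to t$ or $z\to t\to w_i$ supplies
$k-1$ more. In the remaining case, $S$ consists of vertices $p$ and pendant
vertices, and each of these receives $k$ arcs from outside $S$.

If $S$ contains a vertex $t$, a vertex $p$ or a pendant vertex, then $k$ arcs
lead from $S$ to $o$. Suppose that it contains none of these. If $z\in S$, all
$3k(k-1)$ arcs leaving $z$ leave $S$. Otherwise, choose a gadget meeting $S$ and
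the largest $i$ with $w_i\in S$. All $d\geq k$ arcs leaving $w_i$ leave $S$.

To remove the parallel arcs, replace $o$, each $t$ and each pendant vertex by a
complete digraph on $k+1$ vertices, called its block. Every bundle of parallel
arcs has at most $k$ members and has an end at a replaced vertex. We can
therefore attach its members to distinct vertices of that block. A cut that
splits a block has at least $k$ arcs in each direction within the block, and
every other cut corresponds to a cut of the original digraph. The result is
thus $k$-arc-strong, and the out-degrees of $z$ and the $w_i$ are unchanged.

\paragraph{The lower bound.}
Let $T$ be an arborescence satisfying \eqref{eq:strong}, and suppose that every
$w_i$ has at most $\lambda$ children. At least $3k-1$ gadgets do not contain the
root. In such a gadget, the parent of $p$ is some $w_i$. The $\lambda-1$ pendant
blocks of $w_i$ can be entered only from $w_i$. This accounts for $\lambda$
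children, so $T$ does not use the path arc leaving $w_i$.

Consider the set formed by $w_{i+1},\ldots,w_k$ and the block of $t$. Apart from
the unused path arc, every arc entering this set starts at $z$. Hence $z$ has a
child in the gadget. It follows that $z$ has at least $3k-1$ children, contrary
to \eqref{eq:strong}. Some $w_i$ therefore has exactly $\lambda+1$ children.
\qed

\begingroup
\footnotesize
\setlength{\bibsep}{2pt}
\begin{thebibliography}{99}

\bibitem[Bang-Jensen et~al.(2003)]{bty2003}
Bang-Jensen, J., Thomass\'e, S., Yeo, A., 2003. Small degree out-branchings.
\emph{Journal of Graph Theory} 42, 297--307.

\bibitem[Bansal et~al.(2009)]{bkn2009}
Bansal, N., Khandekar, R., Nagarajan, V., 2009. Additive guarantees for
degree-bounded directed network design. \emph{SIAM Journal on Computing} 39,
1413--1431. Preliminary version in STOC 2008.

\bibitem[Bhattacharya et~al.(2026)]{bfw2026}
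Bhattacharya, S., Farokhnejad, E., Wang, H., 2026. Additive one approximation
for minimum degree spanning tree: Breaking the $O(mn)$ time barrier.
arXiv:2602.23448.

\bibitem[Dinitz et~al.(1999)]{dgg1999}
Dinitz, Y., Garg, N., Goemans, M.X., 1999. On the single-source unsplittable
flow problem. \emph{Combinatorica} 19, 17--41.

\bibitem[Duan and Zhang(2017)]{dz2017}
Duan, R., Zhang, T., 2017. Purely combinatorial algorithms for approximate
directed minimum degree spanning trees. arXiv:1707.05123.

\bibitem[F{\"u}rer and Raghavachari(1994)]{fr1994}
F{\"u}rer, M., Raghavachari, B., 1994. Approximating the minimum-degree Steiner
tree to within one of optimal. \emph{Journal of Algorithms} 17, 409--423.

\bibitem[Goemans(2006)]{goemans2006}
Goemans, M.X., 2006. Minimum bounded degree spanning trees. In: Proceedings of
FOCS 2006.

\bibitem[Klein et~al.(2004)]{kkrr2004}
Klein, P.N., Krishnan, R., Raghavachari, B., Ravi, R., 2004. Approximation
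algorithms for finding low-degree subgraphs. \emph{Networks} 44, 203--215.

\bibitem[Krishnan and Raghavachari(2001)]{kr2001}
Krishnan, R., Raghavachari, B., 2001. The directed minimum-degree spanning tree
problem. In: Proceedings of FSTTCS 2001.

\bibitem[Lau et~al.(2009)]{lnss2009}
Lau, L.C., Naor, J., Salavatipour, M.R., Singh, M., 2009. Survivable network
design with degree or order constraints. \emph{SIAM Journal on Computing} 39,
1062--1087.

\bibitem[Nguyen and Vohra(2018)]{nv2018}
Nguyen, T., Vohra, R., 2018. Near-feasible stable matchings with couples.
\emph{American Economic Review} 108, 3154--3169.

\bibitem[Singh and Lau(2015)]{sl2015}
Singh, M., Lau, L.C., 2015. Approximating minimum bounded degree spanning trees
to within one of optimal. \emph{Journal of the ACM} 62, Article 1.

\bibitem[Wu et~al.(2026)]{wxb2026}
Wu, Z., Xu, G., Bir\'o, P., 2026. Capacity modification for matching with
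couples: An integer programming and computational study. arXiv:2610.32793.

\bibitem[Zenklusen(2012)]{zenklusen2012}
Zenklusen, R., 2012. Matroidal degree-bounded minimum spanning trees. In:
Proceedings of SODA 2012. arXiv:1107.5329.

\end{thebibliography}
\endgroup

\end{document}
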